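\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OC}{\mathcal{O}_C}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Green functions and Newton polygons of Barsotti-Tate groups}
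\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a complete algebraically closed extension of $\Q_p$, and $G$ a
Barsotti-Tate group over its ring of integers. By a theorem of Scholze and
Weinstein, $G$ is determined by its Hodge-Tate map. We give formulas for the
main invariants of $G$ that involve only the sup norms of polynomials on the
image of this map. They recover the lattice of invariant differentials, the
degree and the ramification filtration of every finite flat subgroup, and the
Newton polygon. We deduce a description of the image of the
Grothendieck-Messing period map by Markov inequalities, and a $p$-adic Schwarz
lemma in several variables with the optimal exponent.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $p$ be a prime, $C$ a complete algebraically closed extension of $\Q_p$,
and $G$ a Barsotti-Tate group of height $h$ and dimension $d\geq1$ over $\OC$.
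Let $\omega_G$ be its module of invariant differentials. We put
$E_G=\omega_G\otimes C$ and $T_G=\Hom(G,\mu_{p^\infty})$. The Hodge-Tate map
\[
\alpha_G\colon T_G\to\omega_G,\qquad \chi\mapsto\chi^*(dX/X),
\]
has a compact image $\Lam_G$, which spans $E_G$. It is the analogue of the
period lattice of a complex torus, and Scholze and Weinstein \cite{SW} proved
that $G$ is classified by the map $T_G\to E_G$.

Their theorem does not provide formulas for the integral invariants of $G$.
The lattice $\omega_G\subset E_G$ is not part of the data; it is known to agree
with $\OC\Lam_G$ up to a factor $p^{1/(p-1)}$ \cite{F3}. Exact results are
available for groups of dimension one (Fargues \cite{F2}) and for groups with
complex multiplication (Colmez \cite{Co}). For groups close to ordinary ones,
the theory of the canonical subgroup relates the ramification filtration, the
degrees and the Hodge-Tate map; see Abbes-Mokrane \cite{AM}, Tian \cite{Ti},
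Fargues \cite{F3} and Hattori \cite{Hat}. The Newton polygon is obtained in
\cite{SW} from a vector bundle on the Fargues-Fontaine curve.

We show that all these invariants, for every $G$ and every $p$, are classical
invariants of the compact set $\Lam_G$ in the sense of potential theory.

\subsection{}\label{defs}
By a \emph{period lattice} in a $C$-vector space $E$ of dimension $d\geq 1$, we
mean a finitely generated $\Z_p$-submodule $\Lam$ that spans $E$. Let $\cP_n$
be the space of polynomial functions of degree $\leq n$ on $E$, with the norm
$\|P\|_\Lam=\max_{z\in\Lam}|P(z)|$. We write $\lg$ for the real logarithm to
the base $p$. The \emph{Green function} of $\Lam$ is defined on $E$ by Siciak's
formula
\[
g_\Lam(z)=\sup\Bigl\{\tfrac1n\lg|P(z)|\ ;\ n\geq1,\ P\in\cP_n,\
\|P\|_\Lam\leq1\Bigr\}.
\]
Given a basis $\beta$ of $E$, let $V_n$ be the largest absolute value of a
Vandermonde determinant $\det(z_k^I)$, where $I$ runs over the multi-indices
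with $|I|\leq n$ and the points $z_k$ lie in $\Lam$. Put
$l_n=\sum_{|I|\leq n}|I|$. The \emph{transfinite diameter} of $\Lam$ is
$\tau_\beta(\Lam)=\lim V_n^{1/l_n}$; we will see that the limit exists.

\begin{thm}\label{thm1}
Let $G$ be a Barsotti-Tate group of dimension $d\geq1$ over $\OC$. Let
$f\colon G\to G'$ be an isogeny with kernel $H$, and identify $E_{G'}$ with
$E_G$ by $f^*$.

\emph{(i)} We have
$\omega_G=\{z\in E_G\ ;\ g_{\Lam_G}(z)\leq\frac1{p-1}\}$.

\emph{(ii)} Let $\chi\in T_G$, and let $j\geq0$ be real. Then $\chi$ is trivial
on the ramification subgroup $H^{j+}(C)$ of Abbes and Saito if and only if
$g_{\Lam_{G'}}(\alpha_G(\chi))\leq j$.

\emph{(iii)} If $\beta$ is a basis of $\omega_G$, then
$\tau_\beta(\Lam_G)=p^{-1/(p-1)}$. For any basis $\beta$ of $E_G$,
\[
\deg H=d\,\lg\frac{\tau_\beta(\Lam_G)}{\tau_\beta(\Lam_{G'})}.
\]
\end{thm}

Statement (iii) is the $p$-adic counterpart of the fact that the $L^2$-norm of
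a holomorphic volume form on a complex torus is computed by the covolume of the
period lattice. For a Lubin-Tate group over a field with ramification index $e$
and residue field $\F_q$, it reduces to the known valuation
$\frac1{p-1}-\frac1{e(q-1)}$ of the period \cite{ST}. For $H$ killed by $p$,
the annihilator of $H^{j+}$ was computed in terms of congruence groups by Tian
(\cite{Ti} Theorem 1.6). Statement (ii) computes it for every commutative finite
flat group scheme of $p$-power order, since each of them is the kernel of an
isogeny (\cite{BBM} 3.1.1). Together, (i) and (ii) explain why the canonical
subgroup occurs at the level $1/(p-1)$ in \cite{AM} and \cite{Ti}.

\subsection{}
We turn to the special fibre. The \emph{Markov constants} of a period lattice
are
\[
M_n(\Lam)=\sup\bigl\{\|\partial_\gamma P\|_\Lam\ ;\ \gamma\in\Lam,\
P\in\cP_n,\ \|P\|_\Lam\leq1\bigr\},
\]
where $\partial_\gamma$ is the derivative in the direction $\gamma$. For
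$\Lam=\Lam_G$ and integers $n\geq1$, $m\geq0$, let $N(n,m)$ be the least
codimension of a subspace of $\cP_n$ whose elements all satisfy
\begin{equation}\label{small}
\|P\|_{p^m\Lam}\leq n^{-h-1}\|P\|_\Lam .
\end{equation}
These numbers are given by finite linear algebra. Indeed, if the $\gamma_i$
generate $\Lam$, the Mahler expansion shows that the norm of $P\in\cP_n$ is
attained at a point $\sum s_i\gamma_i$ with integers $0\leq s_i\leq n$.

\begin{thm}\label{thm2}
Let $G$ be a Barsotti-Tate group of dimension $d\geq 1$ over $\OC$. Let
$\lam_1,\dots,\lam_h$ be the Newton slopes of its special fibre, and $\lam$ the
largest of them.

\emph{(i)} There is a constant $A$ such that
$p^{-3}n^{\lam}\leq M_n(\Lam_G)\leq An^{\lam}$ for all $n\geq1$.

\emph{(ii)} For every real number $s>0$,
\[
\lim_{n\to\infty}\frac{\lg N(n,\lfloor s\lg n\rfloor)}{\lg n}
=\sum_{i=1}^h\max(\lam_i-s,0).
\]
\end{thm}

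The function of $s$ in (ii) determines the whole Newton polygon. So we obtain a
description of all the Newton strata of the Grassmannian of Hodge-Tate periods
in which no period ring appears.

\subsection{}\label{period}
Let $Y$ be a Barsotti-Tate group over $\overline{\F}_p$ of height $h$ and
dimension $d$, with $0<d<h$. Let $D_C$ be its covariant Dieudonn\'e module
tensored with $C$. A $d$-dimensional quotient $q\colon D_C\to Q$ is called
\emph{admissible} if it is the Hodge quotient $D_C\to\Lie(G)\otimes C$ of a
Barsotti-Tate group $G$ over $\OC$ equipped with a quasi-isogeny to $Y$ modulo
$p$. Grothendieck \cite{Gr} asked for a description of the admissible quotients.
For quotients defined over a discretely valued field the answer is weak
admissibility \cite{CF}, but this condition is not sufficient in general.
Hartl \cite{Har}, Faltings \cite{Fal} and Scholze-Weinstein \cite{SW} answered
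the question in terms of period rings or of the Fargues-Fontaine curve. We
convert the criterion of \cite{SW}, on which our proof relies, into an
inequality for polynomials.

\begin{thm}\label{thm3}
\emph{(i)} There is a period lattice $\Omega\subset D_C$, independent of $q$,
such that the following conditions are equivalent:
\begin{itemize}
\item[(a)] $q$ is admissible;
\item[(b)] $M_n(q(\Omega))=O(n^{1/h})$;
\item[(c)] $M_n(q(\Omega))<p^{-3}n^{1/(h-1)}$ for at least one $n\geq 1$.
\end{itemize}

\emph{(ii)} Suppose that $Y$ is isoclinic. Then $q$ is admissible if and only
if the period lattice $q\circ\End(Y)\subset\Hom(D_C,Q)$ has Markov constants
$O(n^{d/h})$.
\end{thm}

The lattice $\Omega$ is built from the periods of one lifting of $Y$, chosen
once and for all. In (ii) no choice and no period is needed. Condition (c) shows
that admissibility can always be certified in a single degree $n$.

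\subsection{}
Every period lattice is of the form $\Lam_G$. Hence these results can also be
read as theorems of $p$-adic analysis, and we give one application. For a power
series $f=\sum a_Iz^I$, put $|f|_r=\sup|a_I|r^{|I|}$.

\begin{thm}\label{thm4}
Let $K\subset\mathbb{C}_p$ be a finite extension of $\Q_p$, and $0<r<R$. Let
$\Lam\subset K^d$ be a period lattice in $\mathbb{C}_p^d$ that is contained in
the closed polydisc of radius $r$. Put
\[
\mu=\min_{U}\frac{\rk_{\Z_p}(\Lam/\Lam\cap U)}{\dim(\mathbb{C}_p^d/U)},
\]
where $U$ runs over the proper subspaces of $\mathbb{C}_p^d$. There is $c>0$
such that, for all integers $m,t\geq1$ and every $f$ with $|f|_R<\infty$ that
vanishes to order $\geq t$ on a set of representatives of $\Lam/p^m\Lam$,
\[
|f|_r\leq\exp(-c\,t\,p^{m\mu})\,|f|_R .
\]
This is false for every exponent larger than $\mu$.
\end{thm}

The number $\mu$ is the analogue of Waldschmidt's generalized Dirichlet exponent
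\cite{Wa}. The $p$-adic Schwarz lemmas of Serre \cite{Se}, Robba \cite{Rob} and
Roy \cite{Roy} concern well distributed sets and perturbations of product sets.
No such assumption is made here. It is replaced by the theorem of Colmez and
Fontaine.

\subsection{}
Everything rests on one estimate, Proposition \ref{key}. It compares the
polynomials bounded on $\Lam_G$ with the integral distributions on the formal
group of $G$. The polynomials used there go back to Katz \cite{Ka} and to the
$p$-adic Fourier theory of Schneider and Teitelbaum \cite{ST}. For Lubin-Tate
groups their norms were studied by Bannai and Kobayashi \cite{BK}, and Ardakov
and Berger \cite{AB} proved an estimate of the same shape for the Lubin-Tate
group of $\Q_{p^2}$. The Fourier isomorphism for locally analytic functions has
been extended to all Barsotti-Tate groups by Kings-Sprang \cite{KS} and by
Graham-van Hoften-Howe \cite{GHH}. Proposition \ref{key} can be viewed as a
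quantitative companion of their theorem; we prove it directly.

\subsection{}
Section 2 collects what we need about Barsotti-Tate groups over $\OC$. Section 3
contains the main estimate. Theorems \ref{thm1}, \ref{thm2}, \ref{thm3} and
\ref{thm4} are proved in sections 4, 5, 6 and 7 respectively. In section 8 we
illustrate Theorem \ref{thm1} on the canonical subgroup.

\subsection{Notation}\label{notation}
We normalize $v(p)=1$ and $|\cdot|=p^{-v}$, and denote by $\m$ the maximal
ideal of $\OC$. For $\delta\in\Q$ and an $\OC$-lattice $M$, we write $p^\delta M$
for the product of $M$ with an element of valuation $\delta$. The norm on $E_G$
with unit ball $\omega_G$ is written $\|\cdot\|$. For a rational $r>0$, $B(r)$
is the closed polydisc $\{v(x_i)\geq r,\ 1\leq i\leq d\}$. Newton slopes are
normalized so that $\mu_{p^\infty}$ has slope $1$. The degree of the kernel of
an isogeny $f\colon G\to G'$ is the valuation of the determinant of
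$f^*\colon\omega_{G'}\to\omega_G$.

Let $H$ be a finite flat group scheme over $\OC$, and $\OC[x]/I$ a presentation
of its algebra. For a rational $b>0$, the \emph{tubular neighborhood} of
thickening $b$ is the locus in the closed unit polydisc where all elements of
$I$ have valuation $\geq b$. The subgroup $H^b(C)$ consists of the points of $H$
in the connected component of the origin; it does not depend on the presentation
(\cite{AS} \S3, \cite{AM} \S2, \cite{F3}). We put $H^{j+}=\bigcup_{b>j}H^b$.
Over a discretely valued field of absolute ramification index $e$, our $H^b$ is
the group denoted by $H^{eb}$ in \cite{AM} and \cite{Ti}.

\section{Preliminaries on Barsotti-Tate groups over $\OC$}

\subsection{}\label{setup}
Let $G$ be a Barsotti-Tate group over $\OC$ of dimension $d\geq 1$. The fact
that $\Lam_G$ spans $E_G$ is part of the Hodge-Tate exact sequence (\cite{F1}
Ch.~II, \cite{SW}). Let $G^0$ be the connected part of $G$. The restriction map
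$T_G\to T_{G^0}$ is surjective, so $G$ and $G^0$ have the same period lattice.
They also have the same invariant differentials and the same nonzero slopes.

We therefore work with $G^0$, which is a formal Lie group with ring
$\mathcal{R}=\OC[[x_1,\dots,x_d]]$. Let $[p^m]\in\mathcal{R}^d$ be the
multiplication by $p^m$, and $\ell=(\ell_1,\dots,\ell_d)$ the logarithm, with
$\ell_i=x_i+\cdots$. The $d\ell_i$ form a basis of $\omega_G$, by which we
identify $E_G$ with $C^d$. For $z\in E_G$ we put
\[
\eps_z(x)=\exp\bigl(z\cdot\ell(x)\bigr)\in C[[x]],\qquad
z\cdot\ell=\textstyle\sum z_i\ell_i .
\]
Then $\eps_{z+z'}=\eps_z\eps_{z'}$ and $\eps_z\circ[p^m]=\eps_{p^mz}$. An
element $\chi\in T_G$ restricts to a unit of $\mathcal{R}$, and this unit is
$\eps_{\alpha_G(\chi)}$, since both series have the same logarithmic
differential.

\begin{lemma}\label{log}
For every rational $r>1/(p-1)$, the logarithm $\ell$ is an automorphism of
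$B(r)$. The coefficients of degree $k$ of the inverse series $\ell^{-1}$ have
valuation $\geq-(k-1)/(p-1)$.
\end{lemma}

\begin{proof}
Since $d\ell_i$ is integral, the coefficient of $x^I$ in $\ell_i$ has valuation
$\geq-v(I_k)\geq-(|I|-1)/(p-1)$, where $I_k$ is any nonzero entry of $I$. Let
$v(\pi)=r$. Then $\pi^{-1}\ell(\pi x)$ is a tuple of restricted power series
over $\OC$, congruent to $x$ modulo an element of positive valuation. It
therefore has an inverse of the same kind. This proves the first assertion, and
the second follows by letting $r$ tend to $1/(p-1)$.
\end{proof}

\subsection{}\label{isotriv}
By (\cite{SW} Theorem 5.1.4(i)), the group $G^0\otimes\OC/p$ is isogenous to a
group defined over $\overline{\F}_p$. By the Dieudonn\'e-Manin classification,
we may take the latter to be a product of formal groups over $\F_p$ such that,
on a factor of dimension $d'$ and height $h'$, the $h'$-th power of Frobenius
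is $p^{d'}$. To each of the $d'$ coordinates of this factor we attach the
number $h'/d'$. This gives numbers $\mu_1,\dots,\mu_d$, whose minimum is
$1/\lam$, and for $s>0$ we have
\begin{equation}\label{legendre}
\sum_{i=1}^d\max(1-s\mu_i,0)=\sum_{i=1}^h\max(\lam_i-s,0).
\end{equation}
Choose isogenies in both directions whose composites are $p^a$, where $a\geq1$
is such that all $a\mu_i$ are integers. Lift them to
$\varphi,\psi\in\mathcal{R}^d$ without constant term. For every multiple
$m\geq0$ of $a$, put $F_m(x)=(x_i^{p^{m\mu_i}})_i$. Then
\begin{equation}\label{congr}
[p^{m+a}]\equiv\psi\circ F_m\circ\varphi,\qquad
F_{m+a}\equiv\varphi\circ[p^m]\circ\psi\pmod p .
\end{equation}

\begin{lemma}\label{order}
There is $c>0$ such that the following holds for all $m\geq0$.

\emph{(i)} The terms of $[p^m]$ of degree $<c\,p^{m/\lam}$ are divisible by $p$.

\emph{(ii)} Some term of $[p^m]$ of degree $\leq p^{m/\lam}$ is nonzero modulo
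$\m$.
\end{lemma}

\begin{proof}
The first congruence in \eqref{congr} gives (i) for the positive multiples of
$a$. The general case follows by composing with $[p^k]$, $k<a$, and decreasing
$c$. Let $o_m$ be the least degree of a term of $[p^m]$ that is nonzero modulo
$\m$. Then $o_{m+m'}\geq o_mo_{m'}$. The second congruence gives
$o_m\leq p^{(m+a)/\lam}$ when $a$ divides $m$. Hence
$o_m^{ka}\leq p^{(kam+a)/\lam}$ for all $m$ and $k$. Letting $k$ tend to
infinity, we get (ii).
\end{proof}

\subsection{}\label{curve}
The rest of this section is used only in sections 6 to 8. Let $X$ be the
Fargues-Fontaine curve attached to $C$, and $i$ the inclusion of its
distinguished point, whose residue field is $C$. We use the following facts from
\cite{FF}. Every vector bundle on $X$ is a direct sum of stable bundles
$\cO_X(\nu)$, $\nu\in\Q$. We have $H^0(X,\cO_X)=\Q_p$ and $H^1(X,\cO_X)=0$, and
$\cO_X(\nu)$ has a nonzero section if and only if $\nu\geq0$. Tensor products of
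semistable bundles are semistable.

To a Barsotti-Tate group $G$ over $\OC$ or over $\overline{\F}_p$, \cite{SW}
attaches a vector bundle $\cE(G)$ whose slopes are the Newton slopes of $G$. For
$Y$ as in \ref{period}, we have $i^*\cE(Y)=D_C$.

\begin{thm}[\cite{SW} Theorem B, Proposition 5.1.6, Theorem 6.2.1]\label{SWthm}
\emph{(i)} Let $T$ be a free $\Z_p$-module of finite rank, and
$\alpha\colon T\to E$ a linear map whose image is a period lattice. Then there
is a Barsotti-Tate group $G$ over $\OC$ with
$(T_G,E_G,\alpha_G)\simeq(T,E,\alpha)$, and
\[
\cE(G)^\vee\simeq\Ker(T\otimes\cO_X\to i_*E).
\]

\emph{(ii)} A quotient $q\colon D_C\to Q$ as in \ref{period} is admissible if
and only if the bundle $\cF_q=\Ker(\cE(Y)\to i_*Q)$ is trivial.
\end{thm}

We have stated (i) in dual form, after choosing a basis of $\Z_p(1)$. In
\cite{SW}, $G$ is classified by the subspace $\Lie(G)\otimes C$ of
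$T_p(G)\otimes C$, and $\cE(G)$ is the modification of $T_p(G)\otimes\cO_X$
with simple poles along this subspace. The transpose of the inclusion of the
subspace is $\alpha_G\otimes C$.

\section{Polynomials bounded on the period lattice}

\subsection{}
We keep the notation of \ref{setup} and write $\Lam=\Lam_G$. Define polynomials
$P_I$ on $E_G$ by
\[
\eps_z(x)=\sum_IP_I(z)\,x^I .
\]
Then $P_I$ is the sum of $z^I/I!$ and of terms of degree $<|I|$. So the $P_I$
with $|I|\leq n$ form a basis of $\cP_n$. Since $\eps_z\in\mathcal{R}$ for
$z\in\Lam$, we have $\|P_I\|_\Lam\leq1$.

For $P=\sum c_IP_I$ and $f=\sum f_Ix^I\in C[[x]]$, put
\[
\langle P,f\rangle=\sum c_If_I,\qquad
\|P\|_G=\max|c_I|=\sup_{f\in\mathcal{R}}|\langle P,f\rangle| .
\]
We have $\langle P,\eps_z\rangle=P(z)$. If $P\in\cP_n$, then
$\langle P,f\rangle$ depends only on the terms of $f$ of degree $\leq n$.

\begin{prop}\label{key}
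There is a constant $A_0$ such that, for all $n\geq1$ and $P\in\cP_n$,
\[
\|P\|_\Lam\leq\|P\|_G\leq A_0\,n^h\,\|P\|_\Lam .
\]
\end{prop}

\begin{proof}
The first inequality is clear. For the second, we may assume that $G$ is
connected and that $\|P\|_\Lam=1$. Then $|\langle P,\chi\rangle|\leq1$ for all
$\chi\in T_G$, and we have to expand an arbitrary $f\in\mathcal{R}$ in terms of
characters.

(1) Choose $\chi_1,\dots,\chi_d\in T_G$ whose images form a basis of $E_G$, and
put $u_i=\chi_i-1\in\mathcal{R}$. Let $J_0$ be the Jacobian matrix of $u$ at the
origin, $\pi=\det J_0\neq0$ and $c=2v(\pi)$. The matrix $\pi J_0^{-1}$ is
integral. If we substitute $x=\pi y$, then $(\pi J_0^{-1})(u/\pi^2)$ is the sum
of $y$ and of integral terms of higher degree in $y$. Inverting this relation,
we find that $x$ is an integral power series in $u/\pi^2$ without constant term.
Hence every $f'\in\mathcal{R}$ has a formal expansion
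\begin{equation}\label{exp-u}
f'=\sum_Ka_Ku^K,\qquad v(a_K)\geq-c|K| .
\end{equation}

(2) Let $m=\lceil c+\lg n\rceil$. We have $u_i\circ[p^m]=(1+u_i)^{p^m}-1$. For
$1\leq k\leq p^m$, the coefficient of $u_i^k$ in this polynomial has valuation
\[
m-v(k)\geq c-\lg(k/n)\geq c-k/n .
\]
By \eqref{exp-u}, it follows that $f'\circ[p^m]=\sum b_Ju^J$ with
$v(b_J)\geq-|J|/n$. Let $\chi\in T_G$. The series $\chi u^J$ is a $\Z$-linear
combination of elements of $T_G$, so $|\langle P,\chi u^J\rangle|\leq1$.
Moreover $\langle P,\chi u^J\rangle=0$ if $|J|>n$. Therefore
\begin{equation}\label{twist}
\bigl|\langle P,\chi\cdot(f'\circ[p^m])\rangle\bigr|\leq p
\qquad(\chi\in T_G,\ f'\in\mathcal{R}).
\end{equation}

(3) Let $\chi$ run over a set of representatives of $T_G/p^mT_G$, which is the
character group of $G[p^m](C)$. For $f\in\mathcal{R}$, put
\[
f_\chi(x)=\sum_{y\in G[p^m](C)}\chi(y)^{-1}f(x+_Gy)\in\mathcal{R}.
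\]
Then $\sum_\chi f_\chi=p^{hm}f$, and $\chi^{-1}f_\chi$ is invariant under
translation by the points of $G[p^m](C)$. These points are schematically dense
in $G[p^m]$, which is flat with \'etale generic fibre. So $\chi^{-1}f_\chi$ is
invariant under the group scheme $G[p^m]$. Since $[p^m]\colon G\to G$ is a
torsor under this group scheme, we have $\chi^{-1}f_\chi=f'_\chi\circ[p^m]$ with
$f'_\chi\in\mathcal{R}$. Now \eqref{twist} gives
\[
|\langle P,f\rangle|\leq p^{hm+1}\leq p^{h(c+1)+1}n^h . \qedhere
\]
\end{proof}

\begin{cor}\label{radius}
Let $z\in E_G$, and let $r>0$ be rational. If $g_\Lam(z)<r$, then $\eps_z$
converges on $B(r)$. If $\eps_z$ converges on $B(r)$, then $g_\Lam(z)\leq r$.
In particular, $g_\Lam(z+z')\leq\max(g_\Lam(z),g_\Lam(z'))$.
\end{cor}

\begin{proof}
Since $\|P_I\|_\Lam\leq1$, we have $|P_I(z)|\leq p^{|I|g_\Lam(z)}$. This gives
the first assertion. If $\eps_z$ converges on $B(r)$, then
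$|P_I(z)|\leq A'p^{r|I|}$ for some constant $A'$. Let $P\in\cP_n$ with
$\|P\|_\Lam\leq1$. Applying Proposition \ref{key} to $P^k$, we get
\[
|P(z)|^k\leq A_0(kn)^hA'p^{rkn}\qquad(k\geq1),
\]
so $|P(z)|\leq p^{rn}$. The last assertion follows from
$\eps_{z+z'}=\eps_z\eps_{z'}$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{\textit{Proof of (i)}}
Let $r>1/(p-1)$ be rational. By Lemma \ref{log}, $\eps_z$ converges on $B(r)$
if and only if $\exp(z\cdot y)$ does, that is, if and only if
$r>\frac1{p-1}+\lg\|z\|$. By Corollary \ref{radius}, we obtain
\begin{equation}\label{robin}
g_\Lam(z)\leq\tfrac1{p-1}\ \text{ if }\|z\|\leq1,\qquad
g_\Lam(z)=\tfrac1{p-1}+\lg\|z\|\ \text{ if }\|z\|>1 .
\end{equation}
This proves (i). Applying the definition of $g_\Lam$ to linear forms, we recover
the known inclusion
\begin{equation}\label{coker}
p^{1/(p-1)}\omega_G\subset\OC\Lam .
\end{equation}

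\subsection{\textit{Proof of (ii)}}
For $b>0$ the group $H^b$ depends only on the connected part of $H$. So we may
assume that $G$ and $G'$ are connected. In coordinates, $f$ is given by
$f_1,\dots,f_d\in\mathcal{R}$, and the algebra of $H$ is
$\mathcal{R}/(f_1,\dots,f_d)$. By Nakayama's lemma it is a quotient $\OC[x]/I$.
The ideal $I$ contains the characteristic polynomials of the $x_i$, which are
distinguished. By Weierstrass division $\OC[x]/I=\mathcal{R}/I\mathcal{R}$, so
$I\mathcal{R}=(f_1,\dots,f_d)$. The same polynomials show that the tubular
neighborhood of thickening $b$ lies in the open unit polydisc. It is therefore
equal to $f^{-1}(B(b))$.

This space is a finite \'etale $H(C)$-torsor over $B(b)$. The connected
component $Z$ of the origin is a torsor over $B(b)$ under its stabilizer, which
is $H^b(C)$. Let $z=\alpha_G(\chi)$, viewed in $E_{G'}$, and let $\eps'_z$ be
the series attached to $z$ and $G'$. We have $\eps'_z\circ f=\chi$ as formal
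series.

If $\chi$ is trivial on $H^b(C)$, its restriction to $Z$ descends to an analytic
function on $B(b)$. The Taylor series of this function is $\eps'_z$, so
$\eps'_z$ converges on $B(b)$. Conversely, suppose that $\eps'_z$ converges on
$B(b)$. Then $\eps'_z\circ f$ and $\chi$ are analytic functions on the smooth
connected space $Z$ with the same Taylor series at the origin. They are equal,
and so $\chi=1$ on $H^b(C)$.

Thus $\chi$ is trivial on $H^{j+}(C)$ if and only if $\eps'_z$ converges on
$B(b)$ for all rational $b>j$. By Corollary \ref{radius}, this means that
$g_{\Lam_{G'}}(z)\leq j$.

\subsection{\textit{Proof of (iii)}}
We first use the basis $(d\ell_i)$. Let $\nu_n=\dim\cP_n$, so that
$l_n=dn\nu_n/(d+1)$. Choose points $z_1,\dots,z_{\nu_n}\in\Lam$ that realize
$V_n$, and let $\Delta$ be the matrix $(P_I(z_k))$. Then
\[
|\det\Delta|=V_n\prod_{|I|\leq n}|I!|^{-1},\qquad|\det\Delta|\leq1 .
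\]
The Lagrange interpolation polynomials $L_k\in\cP_n$ of these points are
quotients of two Vandermonde determinants. By maximality, $\|L_k\|_\Lam\leq1$.
The entries of $\Delta^{-1}$ are the coordinates of the $L_k$ in the basis
$(P_I)$. Hence Proposition \ref{key} gives $|\det\Delta|\geq(A_0n^h)^{-\nu_n}$.
Since $v(I!)=|I|/(p-1)+O(\lg n)$, we conclude that
\[
\frac{\lg V_n}{l_n}=-\frac1{p-1}+O\Bigl(\frac{\lg n}n\Bigr).
\]

A linear change of coordinates of determinant $\delta$ multiplies the
Vandermonde determinants by $\delta^{l_n/d}$. So, for any basis $\beta$ of $E_G$,
\[
\tau_\beta(\Lam_G)^d=p^{-d/(p-1)}\,\|\beta_1\wedge\dots\wedge\beta_d\|^{-1},
\]
where the norm is the one defined by $\bigwedge^d\omega_G$. Comparing this with
the same formula for $G'$ gives the formula for $\deg H$. \qed

\section{Proof of Theorem \ref{thm2}}

\begin{prop}\label{holder}
There is a constant $A_1>0$ such that $g_\Lam(z)\leq A_1\|z\|^{1/\lam}$ for all
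$z\in E_G$.
\end{prop}

\begin{proof}
Let $z\in p\,\omega_G$. The series $\eps_{z/p}$ converges on $B(2)$ by Lemma
\ref{log}, and $[p]$ maps $B(1)$ into $B(2)$. So $\eps_z$ converges on $B(1)$.
Let $k=\lceil c\,p^{m/\lam}\rceil$, with $c$ as in Lemma \ref{order}. Then
$[p^m]$ maps $B(1/k)$ into $B(1)$, so $\eps_{p^mz}$ converges on $B(1/k)$. By
Corollary \ref{radius}, $g_\Lam\leq c^{-1}p^{-m/\lam}$ on $p^{m+1}\omega_G$ for
all $m\geq0$. This proves the inequality for $\|z\|\leq1/p$. For the other $z$
it follows from \eqref{robin}.
\end{proof}

\subsection{\textit{Proof of (i)}}
Let $P\in\cP_n$ with $\|P\|_\Lam\leq1$, and let $z,\gamma\in\Lam$. We apply
Proposition \ref{holder} to the translate of $P$ by $z$, which has the same norm.
Since $\|\gamma\|\leq1$, we get $|P(z+t\gamma)|\leq p^{A_1}$ for all $t\in C$
with $|t|\leq n^{-\lam}$. Cauchy's inequality gives
$|\partial_\gamma P(z)|\leq p^{A_1}n^\lam$. This is the upper bound.

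For the lower bound, note that $\partial_\gamma P_I(0)$ is the coefficient of
$x^I$ in $\gamma\cdot\ell$. By \eqref{coker}, the coefficients of $\ell$ of
degree $\leq n$ therefore have absolute value $\leq p^{1/(p-1)}M_n(\Lam)$. Put
$m=\lfloor\lam\lg n\rfloor$, and suppose that $M_n(\Lam)<p^{m-2/(p-1)}$. Then the
coefficients of $p^m\ell$ of degree $\leq n$ have valuation $>1/(p-1)$. By Lemma
\ref{log}, the coefficients of $[p^m]=\ell^{-1}(p^m\ell)$ of degree $\leq n$ lie
in $\m$. As $p^{m/\lam}\leq n$, this contradicts Lemma \ref{order}(ii). Hence
$M_n(\Lam)\geq p^{m-2/(p-1)}\geq p^{-3}n^\lam$.

\subsection{\textit{Proof of (ii)}}
Define $U_m\colon\cP_n\to\cP_n$ by $(U_mP)(z)=P(p^mz)$, so that
$\|P\|_{p^m\Lam}=\|U_mP\|_\Lam$. We have
\begin{equation}\label{transpose}
\langle U_mP,f\rangle=\langle P,f\circ[p^m]\rangle .
\end{equation}
Indeed, this holds for $f=\eps_z$, and these series span $C[[x]]$ modulo terms of
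degree $>n$, because the $P_I$ are linearly independent.

Let $m\geq0$ be a multiple of $a$. We claim that, for $n$ large enough
independently of $m$,
\begin{equation}\label{two-sided}
N(n,m+a)\leq k^d\prod_{i=1}^d\Bigl(1+\frac n{p^{m\mu_i}}\Bigr),\qquad
N(n,m)\geq\prod_{i=1}^d\max\Bigl(1,\frac n{d\,p^{(m+a)\mu_i}}\Bigr),
\end{equation}
where $k=\lceil\lg(A_0n^{2h+1})\rceil$.

For the first inequality, put $q_i=p^{m\mu_i}$. By \eqref{congr}, we can write
$[p^{m+a}]=\psi\circ F_m\circ\varphi+p\eta$ with $\eta\in\mathcal{R}^d$. Let
$f\in\mathcal{R}$. By Taylor's formula, modulo $p^k$ and modulo terms of degree
$>n$, the series $f\circ[p^{m+a}]$ is an $\OC$-linear combination of the series
\[
\eta^J\prod_i\varphi_i^{q_iI_i},\qquad|J|<k,\quad0\leq I_i\leq n/q_i .
\]
Let $S\subset\cP_n$ be the subspace orthogonal to all of them. Its codimension
is at most $k^d\prod(1+n/q_i)$. For $P\in S$, \eqref{transpose} and Proposition
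\ref{key} give
\[
\|U_{m+a}P\|_\Lam\leq\|U_{m+a}P\|_G\leq p^{-k}\|P\|_G\leq n^{-h-1}\|P\|_\Lam .
\]

For the second inequality, let $n>A_0$, and let $S\subset\cP_n$ be a subspace on
which \eqref{small} holds. By Proposition \ref{key}, every nonzero $P\in S$
satisfies
\[
\|U_mP\|_G\leq A_0n^h\|U_mP\|_\Lam\leq A_0n^{-1}\|P\|_\Lam<\|P\|_G .
\]
The intersection of $S$ with the unit ball of $\|\cdot\|_G$ is a direct summand
of this ball. Its reduction modulo $\m$ has dimension $\dim S$ and is killed by
$U_m$. By \eqref{transpose}, the codimension of $S$ is thus at least the rank of
$f\mapsto f\circ[p^m]$ on $(\OC/\m)[x]/(x)^{n+1}$. By the second congruence in
\eqref{congr}, this is at least the rank of $f\mapsto f\circ F_{m+a}$, which is
the number of $I$ with $\sum I_ip^{(m+a)\mu_i}\leq n$. Counting those $I$ for
which each term is $\leq n/d$ proves \eqref{two-sided}.

Finally, $N(n,m)$ is a non-increasing function of $m$. We bound
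$\lfloor s\lg n\rfloor$ on both sides by multiples of $a$ at bounded distance
from it. Since $k=O(\lg n)$, \eqref{two-sided} shows that the limit in (ii)
exists and equals $\sum_i\max(1-s\mu_i,0)$. We conclude by \eqref{legendre}. \qed

\section{The image of the period map}

\subsection{}\label{markov-slope}
Let $\alpha\colon T\to E$ be as in Theorem \ref{SWthm}(i), and let $-\lam$ be the
smallest slope of $\Ker(T\otimes\cO_X\to i_*E)$. By Theorems \ref{SWthm}(i) and
\ref{thm2}(i),
\begin{equation}\label{ms}
p^{-3}n^\lam\leq M_n(\alpha(T))\leq An^\lam\qquad(n\geq1).
\end{equation}
We use the notation of \ref{period} and put $\cE=\cE(Y)$. The bundle $\cF_q$ has
rank $h$ and degree $0$. If it is not trivial, it has a stable quotient of
negative degree and of rank $\leq h-1$, hence of slope $\leq-1/(h-1)$.

\subsection{\textit{Proof of Theorem \ref{thm3}(i)}}
The group $Y$ lifts to $\OC$, so there is an admissible quotient
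$q_0\colon D_C\to C^d$. The bundle $\cF_{q_0}$ is trivial. Hence we have an exact
sequence
\[
0\to H^0(X,\cF_{q_0})\to H^0(X,\cE)\to C^d\to0,
\]
whose first term has dimension $h$ over $\Q_p$. Choose a subfield $L\subset C$ of
degree $h$ over $\Q_p$. Let $V\subset H^0(X,\cE)$ be the inverse image of $L^d$,
and $T$ a $\Z_p$-lattice in $V$. We define $\Omega$ to be the image of $T$ in the
fibre $D_C$.

The map $V\otimes\cO_X\to\cE$ restricts to an isomorphism
$H^0(X,\cF_{q_0})\otimes\cO_X\to\cF_{q_0}$, and it induces on the quotients the
surjection $L^d\otimes\cO_X\to i_*C^d$. So it is surjective, and in particular
$\Omega$ spans $D_C$. Its kernel is $\cK^d$, where
$\cK=\Ker(L\otimes\cO_X\to i_*C)$. The bundle $\cK$ has rank $h$ and degree $-1$.
It has no nonzero section, because $L\to C$ is injective. All its stable summands
thus have negative degree, and $\cK\simeq\cO_X(-1/h)$.

Now let $q$ be arbitrary, and put $\cF'=\Ker(T\otimes\cO_X\to i_*Q)$. We have an
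exact sequence
\[
0\to\cO_X(-1/h)^d\to\cF'\to\cF_q\to0 .
\]
If $q$ is admissible, $\cF_q$ is trivial, and all slopes of $\cF'$ are
$\geq-1/h$. By \eqref{ms}, (a) implies (b). It is clear that (b) implies (c). If
$q$ is not admissible, $\cF'$ has a quotient of slope $\leq-1/(h-1)$. By
\eqref{ms}, $M_n(q(\Omega))\geq p^{-3}n^{1/(h-1)}$ for all $n$. So (c) implies (a).

\subsection{\textit{Proof of Theorem \ref{thm3}(ii)}}
Here $\cE$ is semistable of slope $d/h$, so $\cE\otimes\cE^\vee$ is trivial of
rank $h^2$. The algebra $\End(Y)\otimes\Q_p$ has dimension $h^2$ and injects into
its space of sections. Hence $\End(Y)\otimes\cO_X\simeq\cE\otimes\cE^\vee$. In
particular $q\circ\End(Y)$ spans $\Hom(D_C,Q)$, and
\[
\Ker\bigl(\End(Y)\otimes\cO_X\to i_*\Hom(D_C,Q)\bigr)\simeq\cF_q\otimes\cE^\vee .
\]
The smallest slope of this bundle is $\nu-d/h$, where $\nu\leq0$ is the smallest
slope of $\cF_q$. By \eqref{ms}, the Markov constants have the exact order
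$n^{d/h-\nu}$. By Theorem \ref{SWthm}(ii), $\nu=0$ if and only if $q$ is
admissible. \qed

\section{The Schwarz lemma}

\subsection{}
We keep the assumptions of Theorem \ref{thm4}, with $C=\mathbb{C}_p$. Let $G$ be
the group attached by Theorem \ref{SWthm}(i) to the inclusion $\Lam\subset C^d$,
and $\lam$ its largest slope. We first show that $\lam=1/\mu$.

Put $V=\Lam\otimes\Q_p$, and let $K_0$ be the maximal unramified subfield of $K$.
The bundle $\cF=\Ker(V\otimes\cO_X\to i_*C^d)$ is attached to a filtered
isocrystal over $K$, namely the trivial isocrystal $V\otimes K_0$ filtered by the
kernel of $V\otimes K\to K^d$. The theorem of Colmez and Fontaine, in the form
given in (\cite{FF} \S10.5), says that the Harder-Narasimhan filtration of such a
bundle is induced by a filtration by sub-isocrystals. Here these are the
$V'\otimes K_0$, for the subspaces $V'\subset V$. The quotient of $\cF$ defined by
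$V'$ has rank $\dim V/V'$ and degree $-\dim(C^d/CV')$. Hence
\[
\lam=\max_{V'\subsetneq V}\frac{\dim(C^d/CV')}{\dim(V/V')} .
\]
This equals $1/\mu$: one inequality is obtained by taking $U=CV'$, and the other
by taking $V'=V\cap U$.

\subsection{\textit{Proof of Theorem \ref{thm4}}}
By Proposition \ref{holder}, there is $A>0$ such that $g_\Lam\leq A\rho^\mu$ on
the set $\Lam_\rho$ of points at distance $\leq\rho$ from $\Lam$, for all
$\rho>0$. We may assume that $|f|_R\leq 1$, and it suffices to show that
$|f|_r\leq\exp(-c\,t\,p^{m\mu})$, since the value group is dense. Put
\[
\theta=r/R,\qquad\rho=rp^{1-m},\qquad n=\lfloor t/(2A\rho^\mu)\rfloor .
\]
Let $P$ be the sum of the terms of $f$ of degree $\leq n$. Then
$|f-P|_r\leq\theta^{n+1}$. Let $\sigma$ be the maximum of $|f|$ on $\Lam$. For
$0<\rho'\leq r$, the definition of $g_\Lam$, applied to $P$, gives
\begin{equation}\label{BW}
\sup_{\Lam_{\rho'}}|f|\leq p^{nA\rho'^{\mu}}\max(\sigma,\theta^{n+1}).
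\end{equation}
Each point of $\Lam$ is at distance $\leq\rho/p$ from a point of $\Lam$ where $f$
vanishes to order $\geq t$. Expanding $f$ at that zero and using \eqref{BW} with
$\rho'=\rho$, we find
\[
\sigma\leq p^{-t}\sup_{\Lam_\rho}|f|\leq p^{-t/2}\max(\sigma,\theta^{n+1}).
\]
So $\sigma\leq\theta^{n+1}$. Fix $\rho_0\in(0,r)$, independent of $f$, $m$ and $t$,
such that $p^{A\rho_0^\mu}\leq\theta^{-1/2}$. By \eqref{BW},
$|f|_{\rho_0}\leq\theta^{(n+1)/2}$. Since $\lg|f|_{\rho'}$ is a convex function of
$\lg\rho'$, we get
\[
|f|_r\leq\theta^{\kappa(n+1)/2},\qquad\kappa=\frac{\lg(R/r)}{\lg(R/\rho_0)} .
\]
As $n+1\geq t\,p^{m\mu}/(2A(rp)^\mu)$, this is the required inequality.

It remains to see that $\mu$ is optimal. Let $U$ realize the minimum, put
$d'=\dim(C^d/U)$, and write $\Lam=(\Lam\cap U)\oplus\Lam'$, where $\Lam'$ has rank
$\mu d'$. We choose representatives modulo $p^m$ in each summand and take their
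sums. The image of this set in $C^d/U$ has $p^{m\mu d'}$ points. By linear
algebra, there is a nonzero polynomial on $C^d/U$, of degree $\leq tp^{m\mu}$ in
each variable, that vanishes to order $\geq t$ at these points. Its pull-back $f$
to $C^d$ satisfies $|f|_r\geq\theta^{d'tp^{m\mu}}|f|_R$. \qed

\section{The canonical subgroup}

\subsection{}
The existence of canonical subgroups is well known under a bound on the Hodge
height \cite{AM,Ti,F3,Hat}. We explain how the two assertions of (\cite{Ti}
Theorem 1.4), at every level, follow from Theorem \ref{thm1} when the hypothesis
is placed on the Hodge-Tate map instead. For an integer $w\geq0$, put
$\delta_w=p^{-w}/(p-1)$. We say that $G$ is \emph{$w$-ordinary} if there is a
decomposition $T_G=T_0\oplus T_1$, with $T_0$ of rank $d$, such that
$\alpha_G(T_1)\subset p^wM$, where $M=\OC\,\alpha_G(T_0)$.

\begin{lemma}\label{near}
If $G$ is $w$-ordinary, then $M\subset\omega_G\subset p^{-\delta_w}M$.
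\end{lemma}

\begin{proof}
The first inclusion is clear. A basis of $T_0$ maps to a basis of $E_G$. In this
basis $\Lam_0=\alpha_G(T_0)$ is $\Z_p^d$, the period lattice of
$\mu_{p^\infty}^d$. If $y\in C$ and $v(y)\geq w$, then
\[
v\binom yk\geq\sum_{j=1}^w\Bigl\lceil\frac k{p^j}\Bigr\rceil
-\sum_{j\geq1}\Bigl\lfloor\frac k{p^j}\Bigr\rfloor\geq-k\delta_w .
\]
By the Mahler expansion, $g_{\Lam_0}\leq\delta_w$ on $\Lam_0+p^wM$, which contains
$\Lam_G$. So $\|P\|_{\Lam_G}\leq p^{n\delta_w}\|P\|_{\Lam_0}$ for $P\in\cP_n$, and
therefore $g_{\Lam_0}\leq g_{\Lam_G}+\delta_w$. The second inclusion follows from
\eqref{robin}, applied to $G$ and to $\mu_{p^\infty}^d$.
\end{proof}

\begin{prop}
Let $G$ be $w$-ordinary and $1\leq n\leq w$; if $p=2$, assume that $n<w$. Let
$H_n$ be the schematic closure of $G[p^n]^{\frac1{p-1}+}(C)$. Then $H_n(C)$ is
free of rank $d$ over $\Z/p^n\Z$, and the special fibre of $H_n$ is the kernel of
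the $n$-th iterate of Frobenius.
\end{prop}

\begin{proof}
We apply Theorem \ref{thm1}(i) and (ii) to the isogeny $p^n$. An element
$\chi\in T_G$ is trivial on $H_n(C)$ if and only if
$\alpha_G(\chi)\in p^n\omega_G$. As $n\leq w$ and $\delta_w<1$, Lemma \ref{near}
shows that this means $\chi\in p^nT_0\oplus T_1$. This proves the first assertion.

Put $G_0=G$ and $G_k=G/H_k$ for $1\leq k\leq n$. Then $T_{G_k}=p^kT_0\oplus T_1$,
so $G_k$ is $(w-k)$-ordinary. By Lemma \ref{near},
\[
\omega_{G_k}\subset p^{k-\delta_{w-k}}M\subset p^{1-\delta_{w-k}}\omega_{G_{k-1}},
\]
and $\delta_{w-k}<1$ by assumption. So the isogeny $G_{k-1}\to G_k$ has zero
differential on the special fibre, where its kernel therefore contains the kernel
of Frobenius. Both kernels have order $p^d$, so they coincide. The second
assertion follows by composing these $n$ isogenies.
\end{proof}

\end{document}
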